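# Linear independence of the zeros of Dirichlet L-functions over a fixed finite field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix a finite field $\mathbb F_q$. We prove that, as $\deg P\to\infty$, the Linear Independence hypothesis holds for 100% of the Dirichlet characters of $\mathbb F_q[t]$ to prime moduli $P$. It also holds jointly for 100% of the tuples of such characters of any fixed length. Earlier generic independence theorems require $q\to\infty$.

## 1. Introduction

Let $q=p^f$, let $P\in\mathbb F_q[t]$ be monic irreducible of degree $n$, and let $\chi$ be a nontrivial character modulo $P$. Put $\delta=1$ if $\chi$ is trivial on $\mathbb F_q^\times$, and $\delta=0$ otherwise. By Weil's theorem,
$$\sum_{a\text{ monic}}\chi(a)T^{\deg a}=(1-T)^\delta L^*(T,\chi),\qquad L^*(T,\chi)=\prod_{i=1}^{d}(1-\alpha_iT),$$
where $d=n-1-\delta$ and $\alpha_i=\sqrt q\,\exp(\mathrm i\vartheta_i(\chi))$ with $\vartheta_i(\chi)$ real. The Linear Independence hypothesis (LI) for $\chi$ says that $\vartheta_1(\chi),\dots,\vartheta_d(\chi),\pi$ are linearly independent over $\mathbb Q$. Hypotheses of this kind underlie the theory of prime races of Rubinstein–Sarnak [RS] and its function field version by Cha [Cha]. Over function fields there are counterexamples [Cha, Li], so the question is whether LI holds generically.

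### Previous results

Generic LI was proved by Kowalski [Ko] for hyperelliptic curves (see also [BDKL]), by Cha, Fiorilli and Jouve [CFJ] for families of elliptic curves and their symmetric powers, and by Perret-Gentil [PG] for certain characters modulo $t^m$. All these results use big monodromy and the large sieve for Frobenius. They save a factor $q^{-1/\gamma}$ with $\gamma$ at least quadratic in the degree of the $L$-function. They therefore say nothing when $q$ is fixed and the conductor grows, which is the limit analogous to the classical problem.

For fixed $q$, the known results concern much weaker properties. Bui and Florea [BF] showed that more than $67\%$ of the zeros in the quadratic family are simple. After work of Ellenberg, Li and Shusterman [ELS], Koymans, Pagano and Shusterman [KPS] proved that $L(\frac12,\chi)\ne0$ for 100% of imaginary quadratic characters when $q\equiv1\pmod 8$. To my knowledge, LI was not known for a positive proportion of any natural family of growing conductor over a fixed field.

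### New results

**Theorem 1.** Fix a prime power $q$ and $A\ge1$. For all but a proportion $O_{q,A}(n^{-A})$ of the pairs $(P,\chi)$, with $P$ monic irreducible of degree $n$ and $\chi$ a character modulo $P$:

1. $L^*(T,\chi)$ is irreducible over $\mathbb Q(\mu_{q^n-1})$;
2. $\vartheta_1(\chi),\dots,\vartheta_d(\chi),\pi$ are linearly independent over $\mathbb Q$.

More precisely, let $e\le q^{n/\sqrt{\log n}}$ divide $q^n-1$. Then for all but a proportion $O_{q,A}(n^{-A})$ of the $P$, both statements hold for every character of order $(q^n-1)/e$.

In particular, 100% of these $L$-functions have only simple zeros. Also, for almost every $P$, LI holds for each character of order at least $q^n/n^{A}$.

**Theorem 2.** Fix $q$ and $\nu\ge1$. For all but a proportion $O_{q,\nu}((\log n)^{-1/2})$ of the tuples $(P,\chi_1,\dots,\chi_\nu)$, with $P$ as above and each $\chi_j$ a character modulo $P$, all the angles $\vartheta_i(\chi_j)$ together with $\pi$ are linearly independent over $\mathbb Q$.

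Some tuples must be excluded. Indeed, (6.1) below, applied to $x=\prod\alpha_i$, shows that $\sum_i\vartheta_i(\chi^p)-\sum_i\vartheta_i(\chi)\in\mathbb Q\pi$ for every nontrivial $\chi$.

As an application, if $\chi^2\neq1$ the explicit formula gives
$$\frac{m}{q^{m/2}}\sum_{\deg \varpi=m}\chi(\varpi)=-\sum_i \exp(\mathrm im\vartheta_i(\chi))+o(1)\qquad(m\to\infty),$$
where $\varpi$ runs over primes. By the Kronecker–Weyl theorem, for almost every tuple these $\nu$ prime races are distributed like independent planar random walks with uniform unit steps.

The method does not cover characters of small order, such as quadratic characters, or composite moduli. It does not determine the full Galois group of $L^*(T,\chi)$.

### Method

We work at the characteristic $p$. The field of values of a typical character has exponentially many primes above $p$. Modulo each of them, $L^*(T,\chi)$ is a specialization of a special polynomial $Z_k$ of the Goss zeta function. The proof has three steps.

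* We construct many $Z_k$ whose Galois group is a symmetric group of prime degree $\ell\asymp n$. For almost all $P$, this gives a place at which exactly $\ell$ of the $\alpha_i$ are units, and Frobenius permutes them cyclically (§§4–5).
* A factorization of $L^*(T,\chi)$ would give a cyclotomic Weil number that is a short sum of roots of unity. This forces the roots of $P$ to satisfy a nontrivial equation of small degree, which proves irreducibility (§6).
* A lemma on permutation groups shows that $p$-adic valuations then exclude every multiplicative relation (§7).

The congruence with $Z_k$ is classical; see [Go, Ch. 8] and [An, BT]. Short sums of roots of unity come from Cassels and Loxton [Ca, Lo], and were applied to irreducibility by Dvornicich and Zannier [DZ]. Detecting relations by valuations is standard in the study of angle ranks [DKZ].

Throughout, $q$ is fixed and $n$ is large.

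## 2. Reduction modulo $p$

Put $\mathbb A=\mathbb F_q[t]$, $N=q^n-1$, $F=\mathbb F_{q^n}$ and $K=\mathbb Q(\mu_N)$. For $u$ prime to $N$, let $\sigma_u\in\operatorname{Gal}(K/\mathbb Q)$ act on $\mu_N$ by $\zeta\mapsto\zeta^u$. Fix a valuation $v$ of $\overline{\mathbb Q}$ with $v(q)=1$, and identify its residue field with $\overline{\mathbb F}_q$. The residue field of $K$ is $F$. Let $\tau:F^\times\to\mu_N$ be the inverse of reduction.

Instead of counting $P$, we count its roots $\theta\in F$. The characters modulo $P$ are $\chi_k(a)=\tau(a(\theta))^k$. Write $L_k=L^*(T,\chi_k)$, so that $\sigma_uL_k=L_{uk}$. The characters of order $N/e$ are the conjugates of $\chi_e$.

Statement (2) of Theorem 1 says that no product $\prod(\alpha_i/\sqrt q)^{c_i}$ with $0\ne c\in\mathbb Z^d$ is a root of unity. Both statements are therefore Galois invariant, and it suffices to treat $L_e$.

Call a divisor $e$ of $N$ *small* if $e\le q^{n/\sqrt{\log n}}$. The number of divisors of $N$ is $\exp(O(n/\log n))$. Hence $\gcd(k,N)$ is small for all but a proportion $O(n^{-A})$ of the $k$ modulo $N$, and the last assertion of Theorem 1 implies the first. We also have $2^{\omega(N)}=q^{o(n)}$, where $\omega(N)$ is the number of prime divisors of $N$. All estimates below are uniform in small $e$.

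For $k\ge1$, let $s(k)$ and $s_p(k)$ be its digit sums in bases $q$ and $p$. Put $\delta=1$ if $q-1\mid k$, and $\delta=0$ otherwise. Define
$$S_i(k)=\sum_{a\text{ monic},\ \deg a=i}a^k,\qquad Z_k(t;T)=(1-T)^{-\delta}\sum_{i\ge0}S_i(k)T^i .$$
By a theorem of Goss, $Z_k\in\mathbb A[T]$. We use two further published results.

**(Z1)** (Böckle–Sheats [Bö, Thm. 1.2(a)]; see also [Pe].) The largest $i$ with $S_i(k)\ne0$ is
$$D(k)=\min_{0\le i<f}\Big\lfloor \frac{s(p^ik)}{q-1}\Big\rfloor .$$

**(Z2)** (Sheats [Sh, Thm. 1.1].) The roots of $Z_k$ are simple and lie in $\mathbb F_q((1/t))$.

Thus $Z_k$ has degree $D(k)-\delta$ and leading coefficient $\pm S_{D(k)}(k)$. Its inverse roots are integral over $\mathbb A$. They have degree at most $k$ in $t$, because $\deg S_i(k)\le ik$. By its *discriminant* we mean that of the monic reversed polynomial. This is a nonzero element of $\mathbb A$ of degree at most $D(k)^2k$.

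Finally, for $k,k'\ge1$,
$$k\equiv k'\pmod{q^m-1}\ \Longrightarrow\ Z_k\equiv Z_{k'}\pmod{t^{q^m}-t},\tag{2.1}$$
and (Z1) gives $Z_{jq^i}=1$ for $1\le j\le q-1$.

Since $\alpha_i$ and $q/\alpha_i$ are algebraic integers, $0\le v(\alpha_i)\le1$.

**Lemma 3.** Let $0<k<N$, and let $j\in[1,q-1]$ satisfy $j\equiv k\pmod{q-1}$. Then $L_k$ reduces modulo $v$ to $Z_k(\theta;T)$, and its inverse roots satisfy
$$\sum_i\big(1-v(\alpha_i)\big)=\frac{s_p(k)-s_p(j)}{f(p-1)}.$$

*Proof.* The first claim follows from the definitions. For the second, put
$$E=\sum_{a\text{ monic},\ \deg a=n-1}\chi_k(a)=\pm\prod\alpha_i.$$
Let $\rho:F\to\mathbb F_q$ be the coefficient of $\theta^{n-1}$ in the basis $1,\theta,\dots,\theta^{n-1}$. Let $\psi$ be a nontrivial additive character of $\mathbb F_q$, and put $G=\sum_{x\ne0}\tau(x)^k\psi(\rho(x))$.

Sorting by $\rho(x)$ gives $G=-qE$ if $\delta=1$. If $\delta=0$ it gives $G=EG_0$, where $G_0=\sum_{c\in\mathbb F_q^\times}\tau(c)^j\psi(c)$. By Stickelberger's theorem,
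$$v(G)=n-\frac{s_p(k)}{f(p-1)},\qquad v(G_0)=1-\frac{s_p(j)}{f(p-1)}.$$
The formula follows in both cases. ∎

## 3. Short sums of roots of unity

For an algebraic number $x$, let $\|x\|^2$ be the mean of $|x'|^2$ over its conjugates $x'$.

**Lemma 4.** For every $N\ge1$, each $x\in\mathbb Z[\mu_N]$ is an integer combination of at most $2^{\omega(N)}\|x\|^2$ elements of $\mu_N$.

*Proof.* We use Cassels's identities and induction on $N$. The case $N=1$ is clear. Let $N=lN'$ with $l$ prime.

If $l\mid N'$, write $x=\sum_{i<l}x_i\zeta_N^i$ with $x_i\in\mathbb Z[\mu_{N'}]$. Taking relative traces gives $\|x\|^2=\sum\|x_i\|^2$, and induction applies.

If $l\nmid N'$, write $x=\sum_{i<l}x_i\zeta_l^i$ with $x_i\in\mathbb Z[\mu_{N'}]$. Now $(l-1)\|x\|^2=\sum_{i<i'}\|x_i-x_{i'}\|^2$. So some $i'$ satisfies $\sum_i\|x_i-x_{i'}\|^2\le2\|x\|^2$. Apply induction to the coefficients in $x=\sum_i(x_i-x_{i'})\zeta_l^i$. ∎

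Return to $N=q^n-1$. A function $y:\mathbb Z\to F$ has *length at most $w$* if $y(u)=\sum_{i=1}^wc_ig_i^u$ with $c_i\in F$ and $g_i\in F^\times$. By the Vandermonde determinant, if such a function vanishes at $w$ consecutive terms of an arithmetic progression, it vanishes on the whole progression. This is the BCH bound of coding theory.

**Lemma 5.** Let $y$ have length at most $w$, and put $W=2^{\omega(N)}w$. Call $u$ *good* if $\gcd(u,N)=1$ and $y(u)\ne0$. Suppose that some $u_0$ is good.

(a) Any $W$ consecutive integers include a good one.

(b) Let $e\mid N$, let $m$ be a prime not dividing $n(q-1)$, let $c\ge0$, and let $C\equiv eu_0\pmod{q-1}$. Then there is $b$ with $1\le b\le peW$ and $p\nmid b$ such that
$$bq^c(q^m-1)+C=eu\quad\text{with $u$ good.}$$

*Proof.* For each prime $l\mid N$, choose $g_l\in F^\times$ of order $l$. The function $y(u)\prod_{l\mid N}(1-g_l^u)$ has length at most $W$ and is nonzero exactly at the good $u$. This proves (a).

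For (b), note that $\gcd(q^m-1,N)=q-1$, and that $(q^m-1)/(q-1)\equiv m\pmod{q-1}$ is prime to $q-1$. Hence $\gcd(q^c(q^m-1),eN)=q-1$. We can therefore solve
$$b_0q^c(q^m-1)+C\equiv eu_0\pmod{eN},\qquad b_0\equiv1\pmod p.$$
As $b$ runs over $b_0+pe\mathbb Z$, the integer $u$ runs over an arithmetic progression containing a good term. So any $W$ consecutive terms include a good one. ∎

## 4. Special polynomials with symmetric Galois group

**Proposition 6.** Let $\ell$ be a sufficiently large prime and $m\ge2\ell$. Let $j$ be a positive divisor of $q-1$, and let $1\le b<q^{\ell-2}$ with $p\nmid b$. Put
$$k'=bq^2(q^m-1)+jq^\ell,\qquad k=k'+q^{2m}-1 .$$
Then:

(a) $\deg_TZ_k=\ell$ and $s_p(k)=s_p(j)+\ell f(p-1)$.

(b) At each prime of $\mathbb A$ of degree $2m$, outside a set of total degree $O(\ell^2q^{m+\ell})$, inertia acts on the roots of $Z_k$ as a group generated by a transposition.

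(c) $Z_k$ has Galois group $\mathfrak S_\ell$ over $\mathbb F_q(t)$.

*Proof.* **Digits.** Let $\lambda$ be $s_p$ or one of the functions $x\mapsto s(p^ix)$. Each is a weighted sum of base $p$ digits, with weights periodic of period $f$. So $\lambda$ is additive over disjoint blocks of base $q$ digits, and
$$\lambda(q^a-1-x)=a\lambda(q-1)-\lambda(x)\quad(0\le x<q^a),\qquad \lambda(x-1)+\lambda(1)=\lambda(x)\quad(p\nmid x).$$
We have the decompositions into disjoint blocks
$$k=q^{2m}+bq^{m+2}+(j-1)q^\ell+(q^\ell-1-bq^2),$$
$$k'/q^2=bq^m+(j-1)q^{\ell-2}+\big(q^{\ell-2}-1-(b-1)\big).$$
They give $\lambda(k)=\lambda(j)+\ell\lambda(q-1)$ and $\lambda(k')=\lambda(j)+(\ell-2)\lambda(q-1)$. Also $s(p^ij)\le q-1$, with equality exactly when $j=q-1$. By (Z1), $D:=D(k)=\ell+\delta$ and $D(k')=D-2$. This proves (a), and shows that $\deg_T Z_{k'}=\ell-2$.

**A nonzero derivative.** In the rest of the proof, sums are over monic $a$ of degree $D$. Consider
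$$H(X)=\sum_a a(X)\,a(t)^{jq^\ell-1}\in\mathbb A[X],\qquad H(t^{q^i})=S_D(jq^\ell+q^i-1).$$
For $0\le i<\ell$, the last exponent has digit sum $j+i(q-1)<D(q-1)$, so $H(t^{q^i})=0$. For $i=\ell+1$, each $\lambda$ takes the same value on this exponent as on $k$. Hence $H\ne0$.

Moreover $\deg_X H\le\ell$. Indeed, when $\delta=1$, the coefficient $S_D(jq^\ell-1)$ of $X^{\ell+1}$ vanishes, because its exponent has digit sum $D(q-1)-1$.

So the $\ell$ roots we have found are simple. In particular $X=t$ is a simple root, which means that
$$g_0:=\sum_a a'\,a^{jq^\ell-1}\neq0,$$
where $a'=da/dt$. Its degree is at most $Dq^{\ell+1}<q^m/2$. Hence some prime $P_0$ of degree $m$ does not divide $g_0$.

**Irreducibility.** We have $k\equiv k'\equiv jq^\ell\pmod{q^m-1}$, so $Z_k\equiv1\pmod{P_0}$ by (2.1). Since $k\equiv-1\pmod p$,
$$\frac{d}{dt}S_D(k)=-\sum_a a'a^{k-1}\equiv-g_0\not\equiv0\pmod{P_0}.$$
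Thus $P_0$ divides the leading coefficient of $Z_k$ exactly once. The reversed polynomial is Eisenstein at $P_0$, so $Z_k$ is irreducible.

**Transpositions.** The polynomial $g_1=\sum_a a'a^{k'-1}$ is nonzero, because $g_1\equiv g_0\pmod{P_0}$. Let $P_1$ be a prime of degree $2m$ dividing neither $g_1$, nor the leading coefficient of $Z_{k'}$, nor the discriminant of $Z_{k'}$. The excluded primes have total degree $O(\ell^2k')=O(\ell^2q^{m+\ell})$.

By (2.1), $Z_k\equiv Z_{k'}\pmod{P_1}$, and this reduction is separable of degree $\ell-2$. Also $\frac d{dt}S_D(k)\equiv-g_1\not\equiv0\pmod {P_1}$, so $P_1$ divides $S_D(k)$ exactly once. By Hensel's lemma, over the completion at $P_1$ the reverse of $Z_k$ is the product of a polynomial with separable reduction and an Eisenstein quadratic. The quadratic is separable by (Z2). This proves (b).

A transitive group of prime degree containing a transposition is symmetric, which gives (c). ∎

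## 5. Places with a long Frobenius cycle

Call a prime $\ell$ *special* for $(\theta,e)$ if there are $\sigma\in\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$ and a set $U$ of $\ell$ inverse roots of $L_e$, each simple, such that:

* $v(\sigma\alpha)=0$ for $\alpha\in U$, and $v(\sigma\alpha)=1$ for all other inverse roots $\alpha$;
* the residues of the $\sigma\alpha$ with $\alpha\in U$ are distinct and form one orbit under $\operatorname{Gal}(\overline F/F)$.

In this situation, any Frobenius element over $K$ at the valuation $v\circ\sigma$ permutes $U$ cyclically.

**Proposition 7.** For each $A\ge1$ there is $\beta\in(0,1/100)$ with the following property. If $e$ is small, then for all but $O(q^nn^{-A})$ values of $\theta$, at least $n^{1/5}$ primes in $[\beta n,2\beta n]$ are special for $(\theta,e)$.

*Proof.* Fix an even integer $h\ge5(A+1)$ and put $\beta=1/(100h)$. Divide the primes in $[\beta n,2\beta n]$ into $\lceil n^{1/5}\rceil$ classes $\mathcal L$, each satisfying
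$$n^{-1/4}\le\mu:=\sum_{\ell\in\mathcal L}\frac1\ell\le1.$$
It suffices to show that a given class contains a special prime for all but $O(q^nn^{-A-1})$ values of $\theta$.

**Choice of exponents.** Choose a set $\mathcal M$ of primes in $[n/20,n/10]$ that do not divide $n(q-1)$ and are at mutual distance at least $3\log_2n$, with $|\mathcal M|\gg n/\log^2n$. Put $j=\gcd(e,q-1)$. There is $u_0$ prime to $N$ with $eu_0\equiv j\pmod{q-1}$.

For $(\ell,m)\in\mathcal L\times\mathcal M$, apply Lemma 5(b) with $y=1$, $c=2$ and $C=jq^\ell+q^{2m}-1$. It gives $b=q^{o(n)}$. We obtain an exponent $k=k(\ell,m)\le2q^{2m}$ as in Proposition 6, with $k=eu$ and $u$ prime to $N$.

Suppose that the reverse of $Z_k$ remains irreducible over $F$ at $t=\theta$. Then $L_k=\sigma_uL_e$ has exactly $\ell$ unit inverse roots, whose residues form one orbit. By Lemma 3 and Proposition 6(a), $\sum(1-v(\alpha_i))=\ell$. So all its other inverse roots have valuation $1$, and $\ell$ is special. We show that this happens for some $(\ell,m)$.

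**A moment bound in the Galois group.** Let $E_{\ell,m}$ be the splitting field of $Z_{k(\ell,m)}$ over $\mathbb F_q(t)$. Let $G$ be the Galois group of the compositum of all these fields, with the uniform measure. Let $I_{\ell,m}$ be the indicator function of the elements acting as an $\ell$-cycle on the roots of $Z_{k(\ell,m)}$. Put $Y_m=\sum_{\ell\in\mathcal L} I_{\ell,m}$.

The discriminants with second index $m'<m$ have total degree $O(n^4\cdot n^{-6}q^{2m})$. By Proposition 6(b), some prime of degree $2m$ is unramified in all these earlier fields and has transposition inertia in $E_{\ell,m}$. The only normal subgroup of $\mathfrak S_\ell$ containing a transposition is $\mathfrak S_\ell$ itself. Hence $E_{\ell,m}$ is linearly disjoint from the compositum of the earlier fields. It follows that $(Y_m-\mu)_{m\in\mathcal M}$ is a sequence of martingale differences.

For fixed $m$, Goursat's lemma shows that the image of $G$ in $\prod_\ell\mathfrak S_\ell$ contains $\prod_\ell\mathfrak A_\ell$. So a product of $I_{\ell,m}$ over distinct $\ell$ has mean at most $\prod(2/\ell)$. Therefore $\mathbb E\,Y_m^h\ll_h1$.

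Burkholder's inequality [Bu], followed by Minkowski's, gives $\|\sum X_m\|_h^2\ll_h\sum\|X_m\|_h^2$ for martingale differences $X_m$. Thus
$$\mathbb E\Big(\sum_{m\in\mathcal M}(Y_m-\mu)\Big)^h\ll_h|\mathcal M|^{h/2}.\tag{5.1}$$

**Transfer to $F$.** Let $\mathfrak D$ be the product of all the discriminants, so that $\deg\mathfrak D\ll n^4q^{n/5}$. By (Z2), the compositum is split at infinity and has constant field $\mathbb F_q$.

At a ramified prime, one plus the largest upper ramification break of $E_{\ell,m}$ is at most the conductor exponent of its permutation representation. This is at most the valuation of $\mathfrak D$. Hence every representation $\rho$ of $G$ has Artin conductor of degree at most $\dim\rho\cdot\deg\mathfrak D$. For nontrivial irreducible $\rho$, Weil's Riemann hypothesis for Artin $L$-functions gives
$$\sum_{\theta\in F,\ \mathfrak D(\theta)\ne0}\operatorname{tr}\rho(\mathrm{Frob}_\theta)\ll\dim\rho\cdot\deg\mathfrak D\cdot q^{n/2}.$$

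The indicator function of the $\ell$-cycles in $\mathfrak S_\ell$ is
$$\frac1\ell\det(1-g\mid\mathrm{std})=\frac1\ell\sum_i(-1)^i\operatorname{tr}(g\mid\wedge^i\mathrm{std}),$$
where std is the standard representation of dimension $\ell-1$. So a product of at most $h$ of the $I_{\ell,m}$ is a combination, with coefficients bounded by $1$, of characters of total dimension at most $2^{2\beta nh}\le q^{n/50}$. Its mean over $\theta$ therefore differs from its mean over $G$ by $O(q^{-n/4})$.

Expanding the power in (5.1) gives $n^{O(h)}$ such terms. So (5.1) also holds for the mean over the $\theta$ with $\mathfrak D(\theta)\ne0$. By Markov's inequality, the proportion of $\theta$ at which every $Y_m$ vanishes is
$$\ll(|\mathcal M|^{1/2}\mu)^{-h}\ll n^{-h/5}\le n^{-A-1}.\qquad∎$$

## 6. Excluding factors

**Proposition 8.** Fix $\beta\in(0,1/100)$ and let $e$ be small. There are only $O(q^{(1-\beta/2)n})$ values of $\theta$ for which the following holds: $L_e$ has a factor $Q\in K[T]$ of degree $r$, with $1\le r\le(1-\beta)n$, and for some $\sigma$ all inverse roots $\alpha$ of $Q$ satisfy $v(\sigma\alpha)=1$.

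We need two lemmas. For $\xi\ne0$ integral over $\mathbb A$, let $\mathcal Z(\xi)\subset\overline{\mathbb F}_q$ be the set of zeros of its norm to $\mathbb F_q(t)$. An *$r$-product* of a polynomial is the product of a submultiset of $r$ of its inverse roots.

**Lemma 9.** Let $0<k_1,\dots,k_J<N$, and let $0\ne c\in\mathbb Z^J$ satisfy $\sum c_ik_i=0$. Suppose that for each $i\ge2$, every $r$-product $\xi$ of $Z_{k_i}$ satisfies
$$|\mathcal Z(\xi)|>n(k_1+\dots+k_{i-1}).$$
Then the number of $\theta$ for which there are nonzero $r$-products $x_i$ of $Z_{k_i}(\theta;T)$ with $\prod x_i^{2(p-1)c_i}=1$ is at most
$$2(p-1)\,r\Big(\sum_i|c_i|k_i\Big)\prod_i\binom{\deg_TZ_{k_i}}{r}.$$

*Proof.* Form
$$\Phi=\prod_{(\xi_1,\dots,\xi_J)}\Big(\prod_{c_i>0}\xi_i^{2(p-1)c_i}-\prod_{c_i<0}\xi_i^{2(p-1)|c_i|}\Big),$$
where $\xi_i$ runs over the $r$-products of $Z_{k_i}$, one for each $r$-element set of inverse roots. By symmetry $\Phi\in\mathbb A$. Its degree is at most the stated bound, and it vanishes at every $\theta$ in question. It remains to show that $\Phi\neq0$.

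Suppose that one factor vanishes. Let $i$ be the largest index with $c_i\ne0$; then $i\ge 2$. Taking norms gives $\mathcal Z(\xi_i)\subset\bigcup_{i'<i}\mathcal Z(\xi_{i'})$. But $\mathcal Z(\xi_{i'})$ consists of zeros of the leading coefficient of $Z_{k_{i'}}$, so it has at most $nk_{i'}$ elements. This contradicts the hypothesis. ∎

**Lemma 10.** Let $z\ge1$ and $z'=qz+5(z+1)$, and suppose that $r\ge z'$. Let $k=q^M+\kappa$, with $0\le\kappa<q^{r+z}$, $M>r+z$, and $M-z'$ sufficiently large. Suppose that $\deg_TZ_k\ge r$. Then:

(a) $\deg_TZ_k\le r+z+1$, and at most $qz$ of the $r+z$ base $q$ digits of $\kappa$ differ from $q-1$;

(b) every $r$-product $\xi$ of $Z_k$ satisfies $|\mathcal Z(\xi)|>q^{M-z'}/4$.

*Proof.* Part (a) follows from $r\le\deg_TZ_k\le (s(\kappa)+1)/(q-1)$.

By (a), there are $5(z+1)$ positions $l<z'$ at which $\kappa$ has digit $q-1$. For such $l$ and $0\le i<f$, adding $p^iq^l$ to $p^i\kappa$ produces a carry in base $q$. Hence
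$$s\big(p^i(\kappa+q^l)\big)\le s(p^i\kappa)+p^i-(q-1)=s(p^ik)-(q-1).$$
Put $D=D(k)$. By (Z1), $S_D(\kappa+q^l)=0$. For every $a\in\mathbb A$, the difference $a^{q^M}-a^{q^l}$ is divisible by $(t^{q^{M-l}}-t)^{q^l}$. Therefore
$$(t^{q^{M-l}}-t)^{q^l}\ \big|\ S_D(k).$$

Write $\xi\xi'=\pm S_D(k)$, where $\xi'$ is a product of at most $z+1$ inverse roots. Take norms from the splitting field, and let $\varrho$ be the degree of that field. The norm of $\xi'$ has degree at most $\varrho(z+1)k\le2\varrho(z+1)q^M$.

Suppose that $|\mathcal Z(\xi)|\le q^{M-z'}/4$. For each of our positions $l$, at least $q^{M-l}/2$ elements of degree exactly $M-l$ over $\mathbb F_q$ lie outside $\mathcal Z(\xi)$. The norm of $\xi'$ vanishes at each of them to order at least $\varrho q^l$. So its degree is at least $\frac52\varrho(z+1)q^M$, a contradiction. ∎

*Proof of Proposition 8.* Let $x\in\mathbb Z[\mu_N]$ be the product of the inverse roots of $Q$. All its conjugates have absolute value $q^{r/2}$, and $x\bar x=q^r$. The automorphism $\sigma_p$ fixes every prime of $K$ above $p$, so it fixes the ideal $(x)$. By Kronecker's theorem,
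$$\eta:=\sigma_p(x)/x\quad\text{is a root of unity.}\tag{6.1}$$
Thus $\eta^2\in\mu_N$. Let $\gamma\in F^\times$ be the residue of $\eta^2$.

By Lemma 4, there is a function $y$ of length at most $2^{\omega(N)}q^r$ such that $y(u)$ is the residue of $\sigma_ux$ for all $u$ prime to $N$. The hypothesis gives $v(\sigma x)=r$, so $v(\sigma\bar x)=0$. Hence some $u_0$ is good for $y$, and Lemma 5 applies with $W=4^{\omega(N)}q^r$.

Let $u$ be good with $0<eu<N$. All inverse roots of $\sigma_uQ$ are then units at $v$. By Lemma 3, $y(u)$ is a nonzero $r$-product of $Z_{eu}(\theta;T)$. Since $\sigma_p$ induces the $p$-th power map on $F$, (6.1) gives $y(u)^{2(p-1)}=\gamma^u$. Consequently, if $k_i=eu_i$ with each $u_i$ good, then
$$\sum c_ik_i=0\quad\Longrightarrow\quad\prod y(u_i)^{2(p-1)c_i}=1.$$
We now choose the $k_i$ so that Lemma 9 applies. They depend on $\theta$, so we sum the resulting bound over all their possible values.

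**Case 1: $r\le n/100$.** Fix a prime $m\in[n/40,n/30]$ not dividing $n(q-1)$. Lemma 5(a) gives a good $u_1$ with $0<k_1\le eW\le q^{n/100+o(n)}$. Lemma 5(b) gives a good $u_2$ with
$$k_2=b(q^m-1)+j\le q^{n/20},\qquad1\le j\le q-1.$$
By (2.1), $Z_{k_2}\equiv1\pmod{t^{q^m}-t}$. So every $r$-product $\xi$ of $Z_{k_2}$ satisfies $\mathcal Z(\xi)\supset\mathbb F_{q^m}$. Also $q^m>nk_1$.

Apply Lemma 9 with $c=(k_2,-k_1)$. Since $\deg_TZ_{k_i}\le n/20+1$, each pair $(k_1,k_2)$ accounts for $O(nq^{n/5})$ values of $\theta$. There are at most $q^{n/10}$ pairs. Summing over $r$, this case contributes $O(n^2q^{3n/10})$.

**Case 2: $r>n/100$.** Let $z\ge1$ be least with $q^z\ge e4^{\omega(N)}$, so that $z=o(n)$. Put
$$J=\lceil8/\beta\rceil+1,\qquad M_i=r+i\lceil\beta n/(4J)\rceil\quad(1\le i\le J).$$
Lemma 5(a) gives good $u_i$ with $k_i=q^{M_i}+\kappa_i$ and $0\le\kappa_i<eW\le q^{r+z}$. We have $k_i\ll q^{(1-3\beta/4)n}$ and $\deg_TZ_{k_i}\ge r$.

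By Lemma 10(a), there are $q^{o(n)}$ possible tuples $(k_i)$, and the binomial coefficients in Lemma 9 are $q^{o(n)}$. By Lemma 10(b), the hypothesis of Lemma 9 holds, because $M_i-M_{i-1}\gg n$ while $z'=o(n)$.

For each tuple, Siegel's lemma gives a nonzero integer relation $\sum c_ik_i=0$ with
$$|c_i|\le(J\max k_i)^{1/(J-1)}\ll q^{\beta n/8}.$$
Summing the bound of Lemma 9 over $r$ and the tuples gives $q^{(1-5\beta/8+o(1))n}$ values of $\theta$. ∎

## 7. Proof of Theorem 1

We use a classical theorem of Jordan and Manning [Wi, Thm. 13.10] in the following form. *For each $s_0$ there is $C$ such that a primitive permutation group contains the alternating group if it has an element of prime order $\ell>C$ with at most $s_0$ cycles of length $\ell$ and more than $C$ fixed points.*

**Lemma 11.** For each $\beta>0$ there is $C'$ with the following property. Let $\Gamma$ be a transitive permutation group on a set $\Omega$ of size $d$. Let $\gamma\in\Gamma$ have prime order $\ell\ge\beta d$, and let $U$ be an orbit of $\gamma$ of length $\ell$. If the remainder of $d$ modulo $\ell$ exceeds $C'$, then the indicator functions $1_{gU}$, $g\in\Gamma$, span $\mathbb R^\Omega$.

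*Proof.* Take $C$ for $s_0=1/\beta$, and take $C'\ge C/\beta$ large in terms of $\beta$. Note that $\ell>C'$.

Let $B$ be the smallest block of $\Gamma$ containing $U$, and let $H$ be its stabilizer. Then $\gamma\in H$. Take a maximal block properly contained in $B$, possibly a point. Its $H$-translates divide $B$ into $m$ cells of size $a$, and $H$ permutes the cells primitively.

By minimality, $U$ does not lie in one cell. As $\ell$ is prime, $U$ meets $\ell$ cells in one point each. Hence $m\ge\ell$ and $a\le d/m\le1/\beta$.

Suppose that $\gamma$ fixes exactly $m_0$ cells. Since $m\mid d$ and $m\equiv m_0\pmod\ell$, the remainder of $d$ modulo $\ell$ is at most $(d/m)m_0\le m_0/\beta$. So $m_0>C$, and $H$ induces at least $\mathfrak A_m$ on the cells.

Fix $x\in U$. The stabilizer $H_x$ has index $a$ in the stabilizer of the cell of $x$. The group $\mathfrak A_{m-1}$ has no proper subgroup of index at most $a$. Hence $H_x$ is transitive on the other $m-1$ cells.

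Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the span of the $1_{gU}$. The kernel $\Pi(y,z)=\langle\Pi1_y,1_z\rangle$ is symmetric and $\Gamma$-invariant, and
$$\sum_{y\in U}\Pi(y,z)=0\qquad\text{for all }z\in\Omega.\tag{7.1}$$

Choose a cell $B_0$ fixed by $\gamma$. Since $a<\ell$, it is fixed pointwise. For $z\in B_0$ all terms in (7.1) are equal, so $\Pi(x,z)=0$.

Each $y\in U\setminus\{x\}$ can be moved into $B_0$ by an element of $H_x$, so $\Pi(x,y)=0$. Now (7.1) with $z=x$ gives $\|\Pi1_x\|^2=\Pi(x,x)=0$. By transitivity, $\Pi=0$. ∎

*Proof of Theorem 1.* Take $\beta$ from Proposition 7. Let $e$ be small, and let $\theta$ lie outside the exceptional sets of Propositions 7 and 8.

Choose a special prime $\ell\in[\beta n,2\beta n]$ such that the remainder of $d$ modulo $\ell$ exceeds $C'$. This is possible, because only $O(1)$ primes $\ell\ge\beta n$ divide one of $d,d-1,\dots,d-\lceil C'\rceil$. Let $\sigma$ and $U$ be as in the definition of special.

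Frobenius permutes $U$ cyclically. So all of $U$ belongs to one irreducible factor of $L_e$ over $K$. The complementary factor has degree at most $(1-\beta)n$, and all its inverse roots satisfy $v(\sigma\alpha)=1$. By Proposition 8 it is constant. This proves (1).

The Galois group $\Gamma$ of $L_e$ over $K$ is therefore transitive on the set $\Omega$ of inverse roots. Since $\ell^2>d$, a suitable power of Frobenius has order $\ell$ and has $U$ as an orbit.

Suppose that $\prod_{\alpha\in\Omega}(\alpha/\sqrt q)^{c_\alpha}$ is a root of unity. Applying the valuations $v\circ\sigma\circ g^{-1}$ gives
$$\frac12\sum_{\alpha\in\Omega}c_\alpha-\sum_{\alpha\in gU}c_\alpha=0\qquad(g\in\Gamma).$$
Averaging over $g$ gives $(\frac12-\frac\ell d)\sum c_\alpha=0$. Since $\ell<d/2$, we get $\sum c_\alpha=0$. So $c$ is orthogonal to every $1_{gU}$, and $c=0$ by Lemma 11. This proves (2). ∎

## 8. Proof of Theorem 2

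Take $\beta$ from Proposition 7 with $A=1$, and put $e_i=N/\operatorname{ord}\chi_i$. Apart from a proportion $O(1/n)$ of the tuples, each $e_i$ is small, and each $(\theta,e_i)$ satisfies the conclusions of Proposition 7 and Theorem 1. Fix such $\theta,e_1,\dots,e_\nu$. From now on, special primes are taken in $[\beta n,2\beta n]$.

Let $E/\mathbb Q$ be a finite Galois extension containing $K$, $\sqrt q$ and all inverse roots of the $L_{e_i}$. Put $\mathcal G=\operatorname{Gal}(E/\mathbb Q)$ and $\mathcal H=\operatorname{Gal}(E/K)$. We may take $\chi_i=g_i\chi_{e_i}$, with the $g_i\in\mathcal G$ independent and uniform.

For such a character $\chi$, let $\Omega(\chi)$ be its set of inverse roots. Let $V(\chi)\subset E^\times\otimes\mathbb Q$ be the span of the $\alpha/\sqrt q$ with $\alpha\in\Omega(\chi)$. By Theorem 1, $V(\chi)$ is the permutation module $\mathbb Q^{\Omega(\chi)}$ of $\mathcal H$, and $\mathcal H$ is transitive on $\Omega(\chi)$. We must show that the sum of the $V(\chi_i)$ is direct with high probability.

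In the image of $\mathcal H$ in $\operatorname{Sym}\Omega(\chi)$, let $\Delta(\chi)$ be the normal subgroup generated by the elements of prime order at least $\beta n$. Let $X(\chi)\subset V(\chi)$ be its fixed space. The orbits of $\Delta(\chi)$ all have the same size, which is at least $\beta n$. So $\dim X(\chi)\le1/\beta$. Also $X(g\chi)=gX(\chi)$ for $g\in\mathcal G$.

**Step 1.** *Fix $i$ and the $\chi_j$ with $j\ne i$. With probability $1-O(n^{-1/5})$,*
$$V(\chi_i)\cap\sum_{j\ne i}V(\chi_j)\subset X(\chi_i).$$

Choose a Frobenius element in $\mathcal H$ at $v$, and let $\mathcal C\subset\mathcal H$ be its $\mathcal G$-conjugacy class. For $\phi\in\mathcal C$, let $o(\phi)$ be its order on $\bigcup_{j\ne i}\Omega(\chi_j)$. At most $\nu/\beta$ primes $\ell\ge\beta n$ divide $o(\phi)$. There are at least $n^{1/5}$ special primes for $(\theta,e_i)$. So one of them, say $\ell$, divides $o(\phi)$ for only a proportion $O(n^{-1/5})$ of the $\phi\in\mathcal C$.

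Some $\phi_\ell\in\mathcal C$ has an $\ell$-cycle on $\Omega(\chi_{e_i})$. The element $g_i\phi_\ell g_i^{-1}$ is uniform in $\mathcal C$ and has an $\ell$-cycle on $\Omega(\chi_i)$.

Let $\Lambda\triangleleft\mathcal H$ be the pointwise stabilizer of $\bigcup_{j\ne i}\Omega(\chi_j)$. With probability $1-O(n^{-1/5})$, a power of $g_i\phi_\ell g_i^{-1}$ with exponent prime to $\ell$ lies in $\Lambda$. Then $\Lambda$ has at most $1/\beta$ orbits on $\Omega(\chi_i)$. Every element of prime order at least $\beta n$ must preserve each of these orbits. Hence $V(\chi_i)^\Lambda\subset X(\chi_i)$. The intersection in question is fixed by $\Lambda$, which proves Step 1.

**Step 2.** *With the same conditioning, with probability $1-O((\log n)^{-1/2})$,*
$$X(\chi_i)\cap\sum_{j\ne i}X(\chi_j)=0.$$

Put $X=X(\chi_{e_i})$. Let $0\ne x\in X$ have coordinates $(c_\alpha)$, and choose $\alpha_0$ with $c_{\alpha_0}\ne0$. For each special prime $\ell$, transitivity lets us choose $\sigma$ and $U$ with $\alpha_0\in U$. The coordinates of $x$ are constant on $U$, so
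$$v(\sigma x)=\frac12\sum_\alpha c_\alpha-\ell\,c_{\alpha_0}.$$
These values are distinct for distinct $\ell$. So $x$ has at least $n^{1/5}$ conjugates. By Minkowski's theorem, a finite subgroup of $\mathrm{GL}_r(\mathbb Q)$ has order at most $3^{r^2}$. Hence there is $R\gg\sqrt{\log n}$ such that every $\mathcal G$-stable subspace meeting $X$ nontrivially has dimension at least $R$.

Work in a finite-dimensional $\mathcal G$-module containing all our spaces. For a subspace $Y$, let $\varphi(Y)$ be the mean of $\dim(gX\cap Y)$ over $g\in\mathcal G$. Then
$$\varphi(Y+Y')+\varphi(Y\cap Y')\ge\varphi(Y)+\varphi(Y').$$
Let $\rho>0$ be the maximum of $\varphi(Y)/\dim Y$ over $Y\ne0$. By the inequality, the subspaces with $\varphi(Y)=\rho\dim Y$ are closed under sums. The largest of them, $Y_0$, is therefore $\mathcal G$-stable. It follows that
$$0<\rho=\frac{\dim(X\cap Y_0)}{\dim Y_0}\le\frac1{\beta R}.$$
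Now take $Y=\sum_{j\ne i}X(\chi_j)$. The probability that $g_iX\cap Y\ne0$ is at most $\varphi(Y)\le\nu/(\beta^2R)$. This proves Step 2.

Suppose that both conclusions hold for every $i$, and that $\sum x_i=0$ with $x_i\in V(\chi_i)$. Step 1 gives $x_i\in X(\chi_i)$ for all $i$. Step 2 then gives $x_i=0$ for all $i$. ∎
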